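\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\Mct}{\mathcal M^{\mathrm{ct}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\sE}{\mathsf E}
\newcommand{\oh}{\overline h}
\newcommand{\of}{\overline f}
\newcommand{\og}{\overline g}
\newcommand{\tf}{{\tilde f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\un}{\mathbf 1}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator{\Res}{Res}
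\DeclareMathOperator{\Aut}{Aut}
\def\d{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Hierarchies of double ramification type and Pixton's relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the integrable hierarchies of double ramification (DR) type, in every rank and with no semisimplicity assumption. The classical Hamiltonians of DR type are in explicit bijection with the systems of correlators that satisfy Pixton's $3$-spin relations on the moduli spaces of curves of compact type. For a homogeneous version of the quantum Hamiltonians of DR type the same holds on the moduli spaces of stable curves. Along the way we prove that the double ramification cycle relations generate all the $3$-spin relations, which is the converse of a theorem of Clader and Janda. Finally, we construct a polynomial Hamiltonian of DR type that does not come from any partial cohomological field theory.
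\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A cohomological field theory (CohFT) in genus $0$ is the same thing as a solution of the WDVV equations \cite{KM94}, and these equations express the integrability of a dispersionless Hamiltonian hierarchy. Thus, in genus $0$, integrability and the relations in the cohomology of $\oM_{0,n}$ carry the same information. The aim of this paper is to find the corresponding statement in all genera.\\

One direction is well understood. Buryak \cite{Bur15} attached to every CohFT its double ramification (DR) hierarchy, which was quantized in \cite{BR16b} and extended to partial CohFTs in \cite{BDGR18}. Its conjectured equivalence with the Dubrovin--Zhang hierarchy was proved in \cite{BLS24}. Buryak, Dubrovin, Gu\'er\'e and Rossi \cite{BDGR16} observed that the recursion of \cite{BR16a} for the Hamiltonian densities, together with a condition on the unit, already forces a Hamiltonian to be integrable and tau-symmetric. They called such Hamiltonians of DR type. Their definition does not mention curves, and their computations in rank $1$ suggested that it nevertheless produces only the hierarchies of geometric origin. Much of the later work on this question concerns small rank, see \cite{ABLR21,BR25} and the recent proof \cite{Her26} of the Hodge universality conjecture of \cite{DLYZ16} at nonzero dispersion.\\

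In Theorem \ref{theorem:classification} we determine all Hamiltonians of DR type. Each of them comes, by the formula that defines the DR hierarchy, from a unique system of descendant correlators. The systems that occur are exactly those that satisfy the string and dilaton equations and Pixton's $3$-spin relations \cite{Pix12,PPZ15}. Classical integrability corresponds to these relations on the moduli spaces $\Mct_{g,n}$ of curves of compact type, and quantum integrability to the relations on the whole of $\oM_{g,n}$. In the classical case our definition of DR type is that of \cite{BDGR16}. In the quantum case we use a homogeneous and more restrictive version of it, see Remark \ref{remark:quantum}.\\

The relations that first come out of the recursion are not the $3$-spin relations but the DR cycle relations, which state that Pixton's formula for the DR cycle \cite{JPPZ17} vanishes in degrees above $g$. Clader and Janda \cite{CJ18} deduced them from the $3$-spin relations, and several classical vanishing theorems were in turn deduced from them in \cite{CGJZ18}. In Theorem \ref{theorem:relations} we prove that they generate \emph{all} the $3$-spin relations. To our knowledge this converse is new. The proof uses the quantum hierarchy: in the background of a polynomial $W(x)$ its Hamiltonians combine into a free field, whose correlators are given by Givental's formula for $W$ and stay regular when two critical points of $W$ collide.\\

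The classification also shows that the DR type condition does not characterize the hierarchies of geometric origin. In Theorem \ref{theorem:counterexample} we use results of Petersen \cite{Pet16} to obtain a polynomial classical Hamiltonian of DR type, with at most four derivatives, that belongs to no partial CohFT.\\

Section \ref{section:DR type} fixes the definitions, and Section \ref{section:results} contains the statements. Sections \ref{section:ODE} and \ref{section:potentials} relate the Hamiltonians of DR type to the DR cycle relations, Section \ref{section:free fields} derives the $3$-spin relations, and Section \ref{section:proofs} completes the proofs.

\section{Hierarchies of double ramification type}\label{section:DR type}

In this section we recall the definition from \cite{BDGR16}, in a form that covers the classical and the quantum case at once.

\subsection{Formal loop space}

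Let $K$ be a commutative $\mbC$-algebra. Let $V=K^N$, with basis $e_1,\ldots,e_N$, a nondegenerate symmetric form $\eta$ with complex coefficients, and a distinguished vector $\un\in V$ (usually $\un=e_1$). Repeated Greek indices are summed.

Consider fields $u^\alpha$ with $x$-derivatives $u^\alpha_s$, and a variable $\eps$. The \emph{weight} of a monomial is its eigenvalue for
$$
D:=\eps\frac{\d}{\d\eps}+\sum_{s\ge0}u^\alpha_s\frac{\d}{\d u^\alpha_s}.
$$
A differential polynomial is a formal sum of polynomials in $\eps$ and $u^\alpha_s$, one for each weight. A local functional $\of=\int f\,dx$ is a differential polynomial modulo total derivatives and terms that contain no fields. We call $f$ or $\of$ \emph{homogeneous} if every monomial in the coefficient of $\eps^s$ has exactly $s$ derivatives.

The part of a local functional with $n$ fields can be written as
$$
\frac1{n!}\int f_{\alpha_1\ldots\alpha_n}(\d_1,\ldots,\d_n)\,u^{\alpha_1}\cdots u^{\alpha_n}dx,
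$$
where $\d_i$ differentiates the $i$-th factor. The \emph{symbol} $f_{\alpha_1\ldots\alpha_n}\in K[\eps,a_1,\ldots,a_n]/(\sum a_i)$, taken in each weight, is unique if we require it to be symmetric. We write $a_I:=\sum_{i\in I}a_i$ and $\mathbf a_I:=(a_i)_{i\in I}$.

We will also allow explicit dependence on $x$ and on additional fields. A prime denotes $\d_x$, and $\delta_\vp:=\sum_s(\d_x^s\vp^\alpha)\frac{\d}{\d u^\alpha_s}$. On an $x$-independent functional with $n$ fields and $s$ derivatives,
\begin{equation}\label{eq:scaling}
\delta_u=n,\qquad \delta_{u'}=0,\qquad \delta_{xu'}=s-1.
\end{equation}

\subsection{Classical and quantum brackets}

Define the Wick product and the bracket by
\begin{gather*}
f(x)\star g(y):=f(x)\exp\Big(\hbar\sum_{r,s\ge0}\frac{\overleftarrow\d}{\d u^\alpha_r}\,\eta^{\alpha\beta}\,\d_x^r\d_y^s\frac1{(x-y)^2}\,\frac{\overrightarrow\d}{\d u^\beta_s}\Big)g(y),\\
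\{f,\og\}(x):=\frac1\hbar\Res_{y=x}f(x)\star g(y)\,dy.
\end{gather*}
Additional fields are never contracted. After dividing by $\hbar$ we put
$$
\hbar=\nu\eps^2,\qquad \nu\in K\text{ fixed}.
$$
This is the bracket of the free boson vertex algebra \cite{Kac98}. It makes the local functionals a Lie algebra, and $D-2$ is a derivation of it. For $\nu=0$ (the classical case) it is the Poisson bracket of the operator $\eta^{\alpha\beta}\d_x$. We refer to $\nu=1$ as the quantum case. Directly from the definition, for $\chi$ independent of $u$,
\begin{equation}\label{eq:simple brackets}
\Big\{\of,\int\eta(\chi,u)dx\Big\}=\delta_{\chi'}\of,\qquad
\Big\{\of,\frac12\int W\eta(u,u)dx\Big\}=\delta_{(Wu)'}\of\quad\text{for $W=1,x$}.
\end{equation}

Write $\d_x^r\d_y^s(x-y)^{-2}=\int_0^\infty k^{r+1}(-k)^se^{-k(y-x)}dk$. The residue inverts the Laplace transform, so the symbol of $\{\of,\og\}$ is
\begin{equation}\label{eq:symbol of bracket}
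-\sum_{I\sqcup J=\{1,\ldots,n\}}\ \sum_{p\ge1}\frac{\hbar^{p-1}}{p!}\int_{k_1+\cdots+k_p=a_I}k_1\cdots k_p\;f(\mathbf a_I,-\mathbf k)\,g(\mathbf a_J,\mathbf k).
\end{equation}
Here the last $p$ indices of $f$ and $g$ are contracted with $\eta^{-1}$. For $a_I>0$ the integral is over the simplex $k_i\ge0$ with measure $dk_1\cdots dk_{p-1}$, and it is extended to all $a$ as a polynomial.

\subsection{Hamiltonians of DR type}

\begin{definition}\label{definition:DR type}
A homogeneous local functional $\oh$ without linear terms is \emph{of DR type} if
\begin{itemize}
\item[(a)] there are homogeneous differential polynomials $g_{\alpha,d}$, $d\ge-1$, with
$$
g_{\alpha,-1}=\eta_{\alpha\mu}u^\mu,\qquad \d_x(D-1)g_{\alpha,d+1}=\{g_{\alpha,d},\oh\};
$$
\item[(b)] $\un^\alpha\frac{\delta\oh}{\delta u^\alpha}=\frac12\eta(u,u)+\d_x^2r$ for some differential polynomial $r$.
\end{itemize}
\end{definition}

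For $K=\mbC$ and $\nu=0$ this is the classical definition of \cite[Section 5.1]{BDGR16}, except that we discard the Casimirs $\int u^\alpha dx$. The weight $1$ part of (a) for $d=-1$ shows that $\oh$ has only terms of weight $\ge3$. The series $\sum_dg_{\alpha,d}z^{d+1}$ may be shifted by constants and multiplied by a constant matrix $1+O(z)$. We use this freedom to make all terms of $g_{\alpha,d}$, $d\ge0$, of weight $\ge2$. Then the $g_{\alpha,d}$ are unique, and $(D-1)g_{\alpha,0}=\frac{\delta\oh}{\delta u^\alpha}$.

\begin{remark}\label{remark:quantum}
Our bracket is the top degree part of the quantum bracket of \cite{BR16b,BDGR16}, and our $\hbar$ is $-i$ times the one used there. The quantum definition in \cite{BDGR16} allows non-homogeneous Hamiltonians and replaces (b) by weaker conditions. We do not classify that larger class.
\end{remark}

\section{Tautological relations and the classification}\label{section:results}

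In this section we recall the two families of relations, explain what it means for correlators to satisfy them, and state the main results.

\subsection{Strata algebra}

The strata algebra $\sS_{g,n}$ has a basis of stable graphs $[\Gamma,\gamma]$ decorated by monomials $\gamma$ in the $\psi$- and $\kappa$-classes, of degree at most $3g(v)-3+n(v)$ at each vertex $v$ \cite{GP03,PPZ15}. The element $[\Gamma,\gamma]$ represents the push-forward of $\gamma$ under the gluing map. Products, gluing push-forwards and the forgetful push-forward $\pi_*$ are defined on the strata algebras by the usual formulas. We use complex coefficients.

A collection of subspaces $\cI_{g,n}\subset\sS_{g,n}$ is \emph{closed} if it is preserved by relabelling the legs, by $\pi_*$, by gluing two legs together, and by gluing with an arbitrary class. A set of classes \emph{generates} the smallest closed collection that contains their products with all monomials in $\psi_1,\ldots,\psi_n$.

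\subsection{The $3$-spin relations}\label{subsection:3-spin}

We write the graph sum of \cite{PPZ15} in terms of the polynomial
\begin{equation}\label{eq:cubic}
W=\Delta\frac{x^2}2-q\frac{x^3}3.
\end{equation}
Its critical points are $x_+=0$ and $x_-=\Delta/q$, and $\Delta_\pm:=W''(x_\pm)=\pm\Delta$. Near $x_\sigma$ define a coordinate $\zeta=(x-x_\sigma)+\cdots$ by $W-W(x_\sigma)=\Delta_\sigma\zeta^2/2$. For a form $\omega=\sum_{k\ge0}\omega_k\zeta^kd\zeta$ put
$$
\langle\omega\rangle_\sigma:=\sum_{k\ge0}(2k-1)!!\,\omega_{2k}\,(z/\Delta_\sigma)^k.
$$
This is the normalized stationary phase expansion of $\int e^{-W/z}\omega$, and
\begin{equation}\label{eq:by parts}
\langle\vp\,dW\rangle_\sigma=z\langle d\vp\rangle_\sigma.
\end{equation}
Double brackets denote the same operation in two variables $z_1,z_2$.

For polynomial forms $\omega_1,\ldots,\omega_n$ let $\sR_{g,n}(\omega_1,\ldots,\omega_n)$ be the sum over stable graphs $\Gamma$, with coefficient $1/|\Aut\Gamma|$, and over all assignments of signs to the vertices, of the following decorations:
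\begin{itemize}
\item a vertex $v$ of sign $\sigma$ carries $\Delta_\sigma^{g(v)-1}\sum_m\frac1{m!}\pi_{m*}\prod_{j=1}^mT_\sigma(\psi_{n(v)+j})$, where $\pi_m$ forgets $m$ points and $T_\sigma(z):=z(1-\langle dx\rangle_\sigma)$;
\item the leg $i$, at a vertex of sign $\sigma$, carries $\langle\omega_i\rangle_\sigma$ with $z=\psi_i$;
\item an edge carries the following series in its two $\psi$-classes:
\begin{equation}\label{eq:edge}
B_{\sigma\sigma'}(z_1,z_2):=\frac1{z_1+z_2}\Big(\Delta_\sigma\delta_{\sigma\sigma'}-\Big\langle\!\Big\langle\frac{W'(x_1)-W'(x_2)}{x_1-x_2}dx_1dx_2\Big\rangle\!\Big\rangle_{\sigma\sigma'}\Big).
\end{equation}
\end{itemize}
Let $y:=x-\frac\Delta{2q}$. The difference quotient in \eqref{eq:edge} is $-q(y_1+y_2)$, and for $b=0,1$
$$
\langle y^bdx\rangle_\sigma=\Big(-\frac{\Delta_\sigma}{2q}\Big)^b\sum_{m\ge0}\Big(\frac{1+6m}{1-6m}\Big)^b\frac{(6m)!}{(2m)!(3m)!}\Big(\frac{q^2z}{72\Delta_\sigma^3}\Big)^m.
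$$
These are the Faber--Zagier series. Hence, for $\mathbf b\in\{0,1\}^n$,
\begin{equation}\label{eq:degrees}
\sR_{g,n}(y^{b_1}dx,\ldots,y^{b_n}dx)=\sum_{d\ge0}q^{2d-|\mathbf b|}\Delta^{g-1+|\mathbf b|-3d}\,\sR^d_{g,\mathbf b},
\end{equation}
where $\sR^d_{g,\mathbf b}\in\sS_{g,n}$ is, up to a nonzero rational factor, the degree $d$ class of \cite{PPZ15}.

Let $\cP$ be generated by the classes $\sR^d_{g,\mathbf b}$ with $3d>g-1+|\mathbf b|$. This is the space of Pixton's \emph{$3$-spin relations}. Each $\cP_{g,n}$ is an ideal and vanishes in cohomology \cite{Pix12,PPZ15}. In accordance with \cite{Jan18}, the relations say that \eqref{eq:degrees} has no pole at $\Delta=0$.

\subsection{The double ramification cycle relations}

Let $\Gamma$ be a connected graph with integer charges $a_v$ at the vertices, $\sum a_v=0$. Put
$$
C^r_\Gamma(a):=r^{-h^1(\Gamma)}\sum_w\prod_{\{h,h'\}\in E(\Gamma)}\frac{w(h)w(h')}2.
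$$
The sum is over functions $w$ from the half-edges to $\{0,\ldots,r-1\}$ such that $w(h)+w(h')\equiv0$ on each edge and $a_v+\sum_{h\text{ at }v}w(h)\equiv0$ at each vertex, modulo $r$. For large $r$ this is a polynomial in $r$ \cite[Appendix A]{JPPZ17}. Its constant term $C_\Gamma(a)$ is a polynomial in $a$ of degree at most $2|E(\Gamma)|$ \cite{Pix24,Spe24,BMP25}. Let $c_\Gamma(a)$ be the part of degree $2|E(\Gamma)|$, and put $C_\Gamma=c_\Gamma=0$ for disconnected $\Gamma$.

For a stable graph $\Gamma$ and $m\colon E(\Gamma)\to\mbZ_{\ge1}$, let $\Gamma^m$ be obtained by subdividing each edge $e$ into $m_e$ edges. The charge of a vertex is the sum of the $a_i$ over its legs. For $a_1+\cdots+a_n=0$ define
\begin{equation}\label{eq:P}
P_g(a):=\sum_{\Gamma,m}\frac{c_{\Gamma^m}(a)}{|\Aut\Gamma|}\Big[\Gamma,\ \prod_{i=1}^n\exp\Big(\frac{a_i^2\psi_i}2\Big)\prod_{e=\{h,h'\}}\frac{(-\psi_h-\psi_{h'})^{m_e-1}}{m_e!}\Big].
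\end{equation}
Its degree $d$ part $P^d_g(a)$ is homogeneous of degree $2d$ in $a$. With $C$ in place of $c$, formula \eqref{eq:P} is Pixton's class, whose degree $g$ part is the DR cycle \cite{JPPZ17}. So $P_g$ is the top degree part of Pixton's class, studied in \cite{Pix24,BMP25}.

Let $\cQ$ be generated by the coefficients of the polynomials $P^d_g(a)$ with $d>g$. By \cite[Section 6]{CJ18}, the parts of Pixton's class of degree $d>g$ lie in $\cP$ whenever exactly one $a_i$ is negative. By polynomiality all their coefficients lie in $\cP$, so
\begin{equation}\label{eq:CJ}
\cQ\subset\cP.
\end{equation}

\subsection{Potentials}

A \emph{potential} is a series
$$
F=\sum_{g\ge0}\eps^{2g}F_g=\sum_{\substack{g\ge0,\ n\ge1\\2g-2+n>0}}\frac{\eps^{2g}}{n!}\sum_{\sum d_i\le3g-3+n}\langle\tau_{d_1}(e_{\alpha_1})\cdots\tau_{d_n}(e_{\alpha_n})\rangle_g\,t^{\alpha_1}_{d_1}\cdots t^{\alpha_n}_{d_n}
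$$
with coefficients in $K$ that satisfies, up to terms independent of $t$, the string and dilaton equations
$$
\un^\alpha\frac{\d F}{\d t^\alpha_0}=\sum_dt^\alpha_{d+1}\frac{\d F}{\d t^\alpha_d}+\frac12\eta(t_0,t_0),\qquad
\un^\alpha\frac{\d F}{\d t^\alpha_1}=\sum_dt^\alpha_d\frac{\d F}{\d t^\alpha_d}+\eps\frac{\d F}{\d\eps}-2F.
$$

A potential is the same as a system of $S_n$-invariant linear maps $\Omega\colon\sS_{g,n}\otimes V^{\otimes n}\to K$, $n\ge1$, such that
\begin{itemize}
\item[($\Omega$1)] gluing two classes corresponds to contraction with $\eta^{-1}$, and gluing two legs of one class to contraction with $\nu\eta^{-1}$;
\item[($\Omega$2)] $\Omega(\pi_*\gamma;v_1,\ldots,v_n)=\Omega(\gamma;v_1,\ldots,v_n,\un)$, and $\Omega([\oM_{0,3}];v_1,v_2,\un)=\eta(v_1,v_2)$.
\end{itemize}
The correlators are the values of $\Omega$ on $\psi$-monomials. To recover $\Omega$ from them, note that the decorations of a vertex have a basis $\pi_{m*}(\prod\psi_i^{d_i}\prod\psi_{n+j}^{k_j})$ with $k_1\ge\cdots\ge k_m\ge2$. So ($\Omega$1) and ($\Omega$2) prescribe $\Omega$ on a basis of $\sS_{g,n}$, and the remaining cases of ($\Omega$2) are the string and dilaton equations.

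The kernel of $\Omega$ is closed, in the range $n\ge1$. We say that $F$ \emph{satisfies} $\cI$ if $\Omega$ vanishes on $\cI_{g,n}$ for all $n\ge1$. For $\nu=0$ only trees contribute, so only the restriction of $\cI$ to compact type matters.

\subsection{Main results}

\begin{theorem}\label{theorem:classification}
For any $K,V,\eta,\un$ and $\nu$, the formula
\begin{equation}\label{eq:main}
\oh=\sum_{g,n}(2g-2+n)\frac{\eps^{2g}}{n!}\int\Omega\big(P^g_g(\d_1,\ldots,\d_n);e_{\alpha_1},\ldots,e_{\alpha_n}\big)u^{\alpha_1}\cdots u^{\alpha_n}dx
\end{equation}
defines a bijection between the potentials that satisfy the $3$-spin relations and the Hamiltonians of DR type. In particular, a Hamiltonian of DR type contains only even powers of $\eps$.
\end{theorem}

A partial CohFT $c_{g,n}\colon V^{\otimes n}\to H^{\mathrm{even}}(\oM_{g,n})$ gives a potential with $\nu=0$ by $\Omega(\gamma;\cdot)=\int\gamma\lambda_gc_{g,n}(\cdot)$. In this case \eqref{eq:main} is the Hamiltonian $\og_{1,1}$ of its DR hierarchy. A CohFT gives a potential with $\nu=1$ by $\Omega(\gamma;\cdot)=\int\gamma\,c_{g,n}(\cdot)$. In this case \eqref{eq:main} is the top degree part of the quantum DR Hamiltonian $\overline G_{1,1}$, taken without Hodge insertions.

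\begin{theorem}\label{theorem:relations}
For all $g$ and $n$ we have $\cQ_{g,n}=\cP_{g,n}$.
\end{theorem}

\begin{theorem}\label{theorem:counterexample}
\begin{enumerate}
\item[1.] Let $K=\mbC$ and $\nu=0$. There is a polynomial Hamiltonian of DR type, of degree at most $4$ in $\eps$, that is not the Hamiltonian $\og_{1,1}$ of any partial CohFT.
\item[2.] Let $\nu=1$. For a suitable $K$ there is a Hamiltonian of DR type that does not come from a CohFT with coefficients in $K$.
\end{enumerate}
\end{theorem}

\section{A differential equation for Pixton's class}\label{section:ODE}

In this section we prove an identity that holds in the strata algebra before any relations are imposed. Modulo $\cQ$, its part of degree $g+1$ is the top degree version of the formula of \cite{BSSZ15} for the product of the DR cycle with $a_i\psi_i-a_j\psi_j$. We denote by $\boxtimes_p$ the gluing of two classes along their last $p$ legs.

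\begin{proposition}\label{proposition:ODE}
For $i\ne j$ we have
\begin{multline*}
\Big(\frac\d{\d a_i}-\frac\d{\d a_j}\Big)P_g(a)=(a_i\psi_i-a_j\psi_j)P_g(a)\\
-\sum_{\substack{I\sqcup J=\{1,\ldots,n\}\\i\in I,\ j\in J}}\ \sum_{\substack{p\ge1\\g_1+g_2+p-1=g}}\frac1{p!}\int_{k_1+\cdots+k_p=a_I}k_1\cdots k_p\,P_{g_1}(\mathbf a_I,-\mathbf k)\boxtimes_pP_{g_2}(\mathbf a_J,\mathbf k),
\end{multline*}
where only stable factors are included.
\end{proposition}

We first treat a single connected graph $\Gamma$. For a partition $V(\Gamma)=I\sqcup J$ into nonempty sets, let $\Gamma_I,\Gamma_J$ be the induced subgraphs, and call the remaining edges the cut. Give each edge $e$ of the cut a variable $k_e$, subtract it from the charge of its end in $I$, and add it to the charge of its end in $J$. With these charges put
$$
\beta^\Gamma_{I,J}:=\int_{\sum k_e=a_I}\Big(\prod_ek_e\Big)c_{\Gamma_I}c_{\Gamma_J}.
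$$
For disconnected $\Gamma$ put $\beta^\Gamma_{I,J}:=0$.

\begin{lemma}\label{lemma:graph}
For any vertices $v,v'$ we have $\big(\frac\d{\d a_v}-\frac\d{\d a_{v'}}\big)c_\Gamma=-\sum_{I\ni v,\,J\ni v'}\beta^\Gamma_{I,J}$.
\end{lemma}

\begin{proof}
For an edge $e$ that is not a loop, let $\d_e$ be the derivative in the direction that moves charge from one end of $e$ to the other. A unit step in this direction shifts $w$ by $1$ on $e$ and leaves it unchanged elsewhere. The $r$-periodic function $w(r-w)/2$ has second difference $r\delta_{w,0}-1$. So the second difference of $C_\Gamma$ is $C_{\Gamma-e}-C_{\Gamma/e}$. (If $e$ is a bridge, the term with $\delta_{w,0}$ is divisible by $r$ and drops out.) In top degree,
$$
\d_e^2c_\Gamma=c_{\Gamma-e}-c_{\Gamma/e}.
$$

The right-hand side of the lemma obeys the same recursion. If $e$ is not in the cut, then $\d_e$ acts only on one of $c_{\Gamma_I},c_{\Gamma_J}$, and $\d_e^2\beta^\Gamma_{I,J}=\beta^{\Gamma-e}_{I,J}-\beta^{\Gamma/e}_{I,J}$. These partitions are exactly the partitions of $V(\Gamma/e)$. If $e$ is in the cut, assume $a_I>0$ and eliminate $k_e=a_I-\sum_{e'\ne e}k_{e'}$. The arguments of $c_{\Gamma_I}$ and $c_{\Gamma_J}$ are then constant along $\d_e$, which acts only on the factor $\max(k_e,0)$. The second derivative of this factor is $\delta(k_e)$, so $\d_e^2\beta^\Gamma_{I,J}=\beta^{\Gamma-e}_{I,J}$.

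We now use induction on the number $E$ of edges. For $E\le1$ the lemma is immediate, because $c_\Gamma=-a_v^2/2$ for a single non-loop edge. For $E\ge2$ the difference of the two sides is killed by $\d_e^2$ for all edges $e$ of a spanning tree. These directions form a basis, so the difference has degree at most $E$. It is also homogeneous of degree $2E-1>E$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:ODE}]
Differentiating the leg factors in \eqref{eq:P} gives the first term. To differentiate $c_{\Gamma^m}$, apply Lemma \ref{lemma:graph} to the vertices that carry the legs $i$ and $j$. Only partitions of $\Gamma^m$ into two connected parts contribute. Such a partition consists of a partition of $\Gamma$ into two connected parts and, for each edge $e$ of its cut, a choice of one of the $m_e$ segments of $e$. The other segments become pendant paths, and each of these segments contributes the factor $-k_e^2/2$. Summing over $m=m_e$ gives
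$$
k_e\sum_{m\ge1}m\Big(-\frac{k_e^2}2\Big)^{m-1}\frac{(-\psi_h-\psi_{h'})^{m-1}}{m!}=k_e\exp\Big(\frac{k_e^2\psi_h}2\Big)\exp\Big(\frac{k_e^2\psi_{h'}}2\Big).
$$
The two exponentials are the leg factors of $P_{g_1}$ and $P_{g_2}$. The factor $1/p!$ accounts for the ordering of the cut.
\end{proof}

\section{From Hamiltonians to potentials}\label{section:potentials}

In this section we prove the classification with $\cQ$ in place of $\cP$.

\begin{theorem}\label{theorem:Q}
Formula \eqref{eq:main} defines a bijection between the potentials that satisfy $\cQ$ and the Hamiltonians of DR type.
\end{theorem}

In Section \ref{subsection:descendants} we extend a Hamiltonian to a functional with descendants at all points. In Section \ref{subsection:twist} we place it in a background $u=W(x)\un$, and in Section \ref{subsection:reconstruction} we read off the potential from the background $x^2/2$. The last step is suggested by the formula of \cite{BSSZ15} that recovers the fundamental class as a push-forward of the DR cycle, and by the $\mathfrak{sl}_2$-action on the Chow ring of a Jacobian \cite{Pol07,Yin16}.

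\subsection{The splitting equation}

From now on the $t^\alpha_d$ are fields of weight $1$, with $t_0=u$, and $t:=\sum t_dz^d$. Only $u$ is contracted in the bracket. For a test function $f=\sum f_d(x)z^d$ with values in $V$, let $\delta_f$ be the variation $\delta t=f$. We write $\cF_f:=\delta_f\cF$ and $\cF_{f,\tf}:=\delta_f\delta_\tf\cF$. Test functions are treated as additional fields, so in these expressions the terms independent of $t$ are kept.

For a polynomial $W(x)$ put $A:=z\d_x-W'$. The \emph{splitting equation} is
\begin{equation}\tag{$\mathrm S_W$}
M(f,\tf):=\cF_{Af,\tf}-\cF_{f,A\tf}+\{\cF_f,\cF_\tf\}=0.
\end{equation}
We also define
$$
X_W:=\delta_{W\un-W[t/z]_+},\qquad \Lambda_W\cF:=X_W\cF-\frac12\int W\eta(u,u)dx,
$$
where $[\cdot]_+$ discards negative powers of $z$, and $\Lambda_W\cF$ is taken modulo terms independent of $t$. The coefficients of $X_W$ do not involve $u$, so $X_W$ is a derivation of the bracket.

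Suppose that $\cF$ does not depend on $x$. Then $\Lambda_W\cF=\int W\mathsf s\,dx$ for an $x$-independent density $\mathsf s$. If $\Lambda_1\cF=0$, then $\mathsf s$ is a total derivative up to a constant, so $\Lambda_x\cF$ is $x$-independent. If also $\Lambda_x\cF=0$, then $\mathsf s$ is a second derivative up to a constant, so $\Lambda_{x^2/2}\cF$ is $x$-independent.

\subsection{Descendant functionals}\label{subsection:descendants}

A \emph{descendant functional} is a homogeneous $x$-independent local functional $\cG$, with all terms of weight $\ge3$, that satisfies $(\mathrm S_0)$ and
\begin{equation}\label{eq:unit}
\Lambda_1\cG=0,\qquad\Lambda_x\cG=0,\qquad\cG_{z\un}=(D-2)\cG.
\end{equation}
We say that a term of weight $m+2$ has \emph{level} $m$. Levels add under the bracket. Test functions have weight $1$ for this purpose.

\begin{proposition}\label{proposition:descendants}
The map $\cG\mapsto\oh=(D-2)\cG|_{t_{>0}=0}$ is a bijection between descendant functionals and Hamiltonians of DR type. A term of $\cG$ of level $m$ in the fields $t_{d_1},\ldots,t_{d_n}$ has $\sum d_i\le m-1$.
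\end{proposition}

\begin{proof}
In this proof $A=z\d_x$. Put $\cH:=(D-2)\cG$ and $\nabla_f:=\delta_{Af}+\{\cG_f,\cdot\}$.

\emph{Step 1: the map is well defined and injective.} Taking $\tf=z\un$ in $(\mathrm S_0)$ gives
\begin{equation}\label{eq:recursion}
\nabla_f\cH=0.
\end{equation}
At $t_{>0}=0$ this is condition (a) for $d\ge0$, with $g_{\alpha,d}=\frac{\delta\cG}{\delta t^\alpha_d}\big|_{t_{>0}=0}$. The case $d=-1$ holds by the definition of $\oh$. Condition (b) follows from $\Lambda_1\cG=\Lambda_x\cG=0$.

Let $C(f)$ be the level $m$ part of $-\{\cG_f,\cH\}$. It involves only lower levels of $\cG$. Suppress the Greek indices, and write $\cG(\mathbf d)$ for the level $m$ symbol in the fields $t_{d_1},\ldots,t_{d_n}$. Write $C_i(\mathbf d)$ for the symbol of $C(f)$ with $f$ in the $i$-th place. Then \eqref{eq:recursion} reads
\begin{equation}\label{eq:recursion in symbols}
m\,a_i\,\cG(\mathbf d+1_i)=C_i(\mathbf d),
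\end{equation}
where $1_i$ is the $i$-th unit vector. For $n=1$ both $\cG$ and $C_1$ vanish, by homogeneity. For $n\ge2$ the element $a_i$ is not a zero divisor. So $\oh$ determines $\cG$, and the bound on $\sum d_i$ follows by induction.

\emph{Step 2: solving \eqref{eq:recursion}.} Let $\oh$ be of DR type, and set $\cG|_{t_{>0}=0}:=(D-2)^{-1}\oh$. Observe first that \eqref{eq:recursion} implies $(\mathrm S_0)$, level by level. Indeed, applying $\delta_\tf$ and antisymmetrizing gives
$$
\cH_{Af,\tf}-\cH_{f,A\tf}+\{\cG_f,\cH_\tf\}+\{\cH_f,\cG_\tf\}=0,
$$
which in level $m$ is $m$ times $(\mathrm S_0)$.

Suppose that \eqref{eq:recursion} is solved in levels below $m$. By \eqref{eq:recursion} and $(\mathrm S_0)$ in those levels, $\delta_{Af}C(\tf)-\delta_{A\tf}C(f)$ is the level $m$ part of
$$
\{\{\cG_f,\cG_\tf\},\cH\}-\{\cG_f,\{\cG_\tf,\cH\}\}+\{\cG_\tf,\{\cG_f,\cH\}\},
$$
which vanishes by the Jacobi identity. In symbols,
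\begin{equation}\label{eq:Koszul}
a_jC_i(\mathbf d+1_j)=a_iC_j(\mathbf d+1_i).
\end{equation}
Hence, for $n\ge2$, equation \eqref{eq:recursion in symbols} defines $\cG(\mathbf d)$ for $\mathbf d\ne0$ as a symmetric rational function, independently of the choice of $i$. We check that it is a polynomial.
\begin{itemize}
\item If $n=2$, then $C_i$ is homogeneous of positive degree in a single variable.
\item If $n\ge3$ and two exponents $d_i,d_j$ are positive, then $a_i,a_j$ are independent variables, and \eqref{eq:Koszul} gives the divisibility.
\item If only one exponent is positive, then \eqref{eq:recursion in symbols} is the recursion (a), and the symbol of $g_{\alpha,d}$ solves it.
\end{itemize}

\emph{Step 3: the equations \eqref{eq:unit}.} Call an $x$-independent functional $\cE$ flat if $\nabla_f\cE=0$. A flat functional that vanishes at $t_{>0}=0$ is linear in $t$. Indeed, linear terms are flat and can be subtracted. The lowest weight part of the rest then satisfies $a_i\cE(\mathbf d+1_i)=0$ with $n\ge2$, so it is zero.

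By (b), $\un^\alpha g_{\alpha,0}-\frac12\eta(u,u)$ is a second derivative. Multiply (a) for $d=0$ by $x\un^\alpha$ and integrate. By \eqref{eq:simple brackets} and \eqref{eq:scaling},
$$
(D-1)\un^\alpha\og_{\alpha,1}=\Big\{\oh,\frac12\int x\,\eta(u,u)dx\Big\}=\delta_{(xu)'}\oh=(D-1)\oh.
$$
So $\cG_{z\un}-\cH$ vanishes at $t_{>0}=0$. It is flat by $(\mathrm S_0)$ and \eqref{eq:recursion}. Being homogeneous of weight $\ge2$, it has no linear terms. Therefore $\cG_{z\un}=\cH$.

Next let $W=1$ or $W=x$. We may substitute $\tf=W\un-W[t/z]_+$ in $(\mathrm S_0)$, because this expression does not involve $u$. We have $A\tf=zW'\un-(Wt)'+(Wu)'$ and $\delta_{Af}\tf=-Wf'$. Together with \eqref{eq:simple brackets} this gives
$$
\nabla_f(\Lambda_W\cG)=\delta_{zW'\un-(Wt)'}\,\cG_f-\cG_{Wf'}.
$$
By \eqref{eq:scaling}, the right-hand side is $0$ for $W=1$, and it is $\delta_f(\cG_{z\un}-\cH)=0$ for $W=x$. By (b), both $\Lambda_1\cG$ and $\Lambda_x\cG$ vanish at $t_{>0}=0$. As before, $\Lambda_1\cG=0$. Then $\Lambda_x\cG$ is $x$-independent and flat, hence linear. Its coefficient of $\eps^s$ has $s-1$ derivatives, so only $s=1$ can occur. Such a term comes from level $1$ of $\cG$, which involves only $u$, and so it vanishes.
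\end{proof}

\subsection{Twisting by a polynomial}\label{subsection:twist}

Let $L$ be the linearization of $(\mathrm S_W)$ at $\cF$:
$$
L(\cE):=\cE_{Af,\tf}-\cE_{f,A\tf}+\{\cE_f,\cF_\tf\}+\{\cF_f,\cE_\tf\}.
$$

\begin{lemma}\label{lemma:key}
For any $\cF$, $W$ and any polynomial $U(x)$, with $\Pi f:=U[f/z]_+$, we have
$$
L(\Lambda_U\cF)-\cF_{U'f,\tf}+\cF_{f,U'\tf}=X_UM(f,\tf)-M(\Pi f,\tf)-M(f,\Pi\tf).
$$
\end{lemma}

\begin{proof}
From the definition of $\Lambda_U$,
\begin{align}
(\Lambda_U\cF)_f&=X_U\cF_f-\cF_{\Pi f}-\int U\eta(f_0,u)dx,\label{eq:first variation}\\
(\Lambda_U\cF)_{f,\tf}&=X_U\cF_{f,\tf}-\cF_{\Pi f,\tf}-\cF_{f,\Pi\tf}-\int U\eta(f_0,\tf_0)dx.\notag
\end{align}
Substitute these into $L$. The terms with $X_U$ give $X_UM(f,\tf)$. The two integrals coming from the second line cancel, since $(Af)_0=-W'f_0$. By \eqref{eq:simple brackets}, the integrals coming from the first line contribute $\cF_{(Uf_0)',\tf}-\cF_{f,(U\tf_0)'}$. The lemma now follows from the identity $A\Pi f=\Pi Af+U'f-(Uf_0)'$.
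\end{proof}

For a descendant functional $\cG$ define
$$
\cG^W:=\cG+\sum_{j\ge1}\frac1{j!}X_W^{j-1}\Lambda_W\cG.
$$

\begin{lemma}\label{lemma:twist}
Only the terms with $2j\le s$ contribute to the coefficient of $\eps^s$ in $\cG^W$, and its variational derivatives depend on $W$ only through $W'',W''',\ldots$, polynomially in each weight. The functional $\cG^W$ has only terms of weight $\ge3$. It satisfies $(\mathrm S_W)$, the equations \eqref{eq:unit}, and
\begin{equation}\label{eq:flow}
\frac d{d\tau}\cG^{W+\tau U}=\Lambda_U\cG^{W+\tau U}.
\end{equation}
\end{lemma}

\begin{proof}
The derivations $X_U$ and $X_W$ commute, and $X_U\frac12\int W\eta(u,u)dx=\int UW\eta(u,\un-t_1)dx$ is symmetric in $U,W$. So the affine vector fields $\Lambda_W$ commute, and $X_{W_1}\cdots X_{W_{j-1}}\Lambda_{W_j}\cG$ is symmetric in the $W_i$. Its variational derivatives are homogeneous differential polynomials in $t$ and the $W_i$, linear in each $W_i$. They vanish when some $W_i$ is $1$ or $x$, so each $W_i$ carries at least two derivatives. This proves the first sentence and the claim about weights.

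Since $\cG^W$ is the time one flow of $\Lambda_W$, commutativity gives \eqref{eq:flow} and the first two equations in \eqref{eq:unit}. The third holds because $\delta_{z\un}-D+2$ commutes with $X_W$ and kills $\int W\eta(u,u)dx$.

Finally, let $M_\tau$ be the left-hand side of $(\mathrm S_{\tau W})$ for $\cG^{\tau W}$. By Lemma \ref{lemma:key}, $\frac d{d\tau}M_\tau$ is a linear expression in $M_\tau$. Since $M_0=0$, all Taylor coefficients of $M_\tau$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:Q}}\label{subsection:reconstruction}

Let $W=x^2/2$. For an $x$-independent $\cF$, the symbol of $\cF_{xf,\tf}-\cF_{f,x\tf}$ is obtained by applying $\frac\d{\d a_1}-\frac\d{\d a_2}$. So $(\mathrm S_W)$ expresses all first derivatives of a symbol through terms of lower level or of lower degree in $a$. This gives the following uniqueness statement.
\begin{itemize}
\item[(U)] An $x$-independent solution $\cF$ of $(\mathrm S_W)$ with terms of weight $\ge3$ is determined by its part without derivatives. The same holds for $x$-independent solutions of $L(\cE)=0$.
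\end{itemize}

For a potential $F$, let $PF$ be the local functional whose symbol in the fields $t^{\alpha_1}_{d_1},\ldots,t^{\alpha_n}_{d_n}$ is
$$
\sum_g\eps^{2g}\,\Omega\Big(P_g(a)\prod\psi_i^{d_i};e_{\alpha_1},\ldots,e_{\alpha_n}\Big).
$$
Its part without derivatives is $\int F\,dx$. By Proposition \ref{proposition:ODE}, ($\Omega$1) and \eqref{eq:symbol of bracket}, it satisfies $(\mathrm S_W)$. Let $\sE:=\frac12(\eps\d_\eps-\deg)$, where $\deg$ counts derivatives. The class $P^d_g$ contributes to the eigenvalue $g-d$. Therefore $F$ satisfies $\cQ$ if and only if $PF$ has no components of negative eigenvalue.

Let $\cG$ be a descendant functional. By Lemma \ref{lemma:twist}, $\cG^W$ is $x$-independent, and its $j$-th term has $\sE$-eigenvalue $j$. Let $\int F\,dx$ be its part without derivatives. The $j$-th term contributes only to the coefficient of $\eps^{2j}$ in $F$, so $F$ is even in $\eps$. Each application of $X_W$ raises $\sum d_i-n$ by one, so Proposition \ref{proposition:descendants} gives $\sum d_i\le3g-3+n$ in $F_g$. The string and dilaton equations follow from \eqref{eq:unit}. So $F$ is a potential, and $\cG^W=PF$ by (U). It follows that $F$ satisfies $\cQ$ and that $\cG$ is the component of $PF$ of eigenvalue $0$. With Proposition \ref{proposition:descendants}, this shows that every Hamiltonian of DR type has the form \eqref{eq:main}.

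For the converse we need one more lemma. It is closely related to the push-forward identities for the top degree part of Pixton's class in \cite{Pix24,BMP25}.

\begin{lemma}\label{lemma:sl2}
For any potential $F$, the functional $\cF=PF$ satisfies \eqref{eq:unit} and $\Lambda_W\cF=\sE\cF$.
\end{lemma}

\begin{proof}
We apply (U) repeatedly. We have $L(\cF_{z\un})=\delta_{z\un}M=0$, and $L((D-2)\cF)=0$ because $(\mathrm S_W)$ is graded by level. So the dilaton equation for $F$ implies the one for $\cF$. By Lemma \ref{lemma:key}, $L(\Lambda_1\cF)=L(\Lambda_x\cF)=0$. The string equation then gives $\Lambda_1\cF=0$. Thus $\Lambda_x\cF$ is $x$-independent. All its terms have an odd number of derivatives, so it vanishes too.

In $(\mathrm S_W)$, the operator $z\d_x$ and the bracket shift the $\sE$-eigenvalue by $-\frac12$, and the terms with $W'=x$ shift it by $+\frac12$. Applying $\sE+\frac12$ to $(\mathrm S_W)$ and using Lemma \ref{lemma:key}, we get
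$$
L(\sE\cF)=\cF_{xf,\tf}-\cF_{f,x\tf}=L(\Lambda_W\cF).
$$
It remains to compare the parts without derivatives. Write $F_{\alpha,d}:=\d F/\d t^\alpha_d$. By \eqref{eq:P}, the part of $\cF$ with two derivatives is
$$
\cF^{[2]}=\int\Big(\frac12\sum_d(t^\alpha_d)''F_{\alpha,d+1}-\frac14\eta^{\alpha\beta}F_{\alpha,0}''F_{\beta,0}\Big)dx.
$$
The string equation gives $X_WF_{\alpha,d+1}=WF_{\alpha,d}$ and $X_WF_{\alpha,0}=W\eta_{\alpha\mu}u^\mu$. Hence
\begin{align*}
X_W\cF^{[2]}&=\frac12\int\Big(W''\un^\alpha F_{\alpha,1}-\sum_d\big(W''t^\alpha_d+2W'(t^\alpha_d)'\big)F_{\alpha,d}\Big)dx\\
&=\frac12\int\Big(\un^\alpha F_{\alpha,1}-\sum_dt^\alpha_dF_{\alpha,d}+2F\Big)dx=\frac12\int\eps\frac{\d F}{\d\eps}dx,
\end{align*}
which is the part of $\sE\cF$ without derivatives.
\end{proof}

Now let $F$ satisfy $\cQ$, and write $PF=\sum_{j\ge0}\cF^{(j)}$ with $\sE\cF^{(j)}=j\cF^{(j)}$. The lowest components of $(\mathrm S_W)$ and \eqref{eq:unit} say that $\cG:=\cF^{(0)}$ is a descendant functional. So \eqref{eq:main} is of DR type. Lemma \ref{lemma:sl2} also gives $\Lambda_W\cG=\cF^{(1)}$ and $X_W\cF^{(j)}=(j+1)\cF^{(j+1)}$ for $j\ge1$. Therefore $PF=\cG^W$, and the Hamiltonian determines $F$. Theorem \ref{theorem:Q} is proved.

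\section{Free fields and the $3$-spin relations}\label{section:free fields}

In this section $\nu=1$, so $\hbar=\eps^2$. We prove the following statement.

\begin{theorem}\label{theorem:3-spin}
If a potential satisfies $\cQ$, then $\Omega\big(\sR^d_{g,\mathbf b}\prod\psi_i^{d_i};\cdot\big)=0$ for $n\ge1$ and $3d>g-1+|\mathbf b|$.
\end{theorem}

Let $\cG$ be the descendant functional of the potential $F$, and let $W$ be the cubic \eqref{eq:cubic}. We extend scalars to the rings
$$
K_0:=K[q^{\pm1},\Delta],\qquad K_1:=K[q,\Delta^{\pm1}],\qquad K_2:=K[q^{\pm1},\Delta^{\pm1}].
$$
The constructions at one critical point (Sections \ref{subsection:local} and \ref{subsection:background}) are defined over $K_1$. In Section \ref{subsection:global} we define correlators over $K_0$, and in Section \ref{subsection:final} we identify them with the graph sum $\sR_{g,n}$. The operators $J(\vp)$ below are modelled on the $x$-$y$ swap formula of topological recursion \cite{ABDKS22}. The computation of the edge factor follows \cite{Eyn14,DOSS14}.

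\subsection{A free field at a critical point}\label{subsection:local}

We work at $x_+=0$. The point $x_-$ is treated in the same way, with the coordinate $x-x_-$ and with $-\Delta$ in place of $\Delta$.

Let $\mathsf M$ be the ring of polynomials in $\eps^{\pm1}$ and in the jets of the fields $t_d$ at $x=0$, completed with respect to the weight. Let $\mathsf F$ be its quotient by the jets of $t_{>0}$, and let $\ev$ set all jets to zero. For a density $G$ whose coefficients are Laurent series in $x$, define
$$
\widehat G\,m:=\frac1\hbar\Res_{x=0}G(x)\star m(0)\,dx,\qquad m\in\mathsf M,
$$
where the fields in $G$ are expanded in Taylor series. Total derivatives act by zero. The commutator formula for the free boson \cite{Kac98} reads
\begin{equation}\label{eq:commutator}
[\widehat G_1,\widehat G_2]=-\widehat{\{G_1,\overline G_2\}}.
\end{equation}
If $\vp$ is regular at $0$, then $\widehat{\eta(\vp,u)}=\delta_{\vp'}$.

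Put $g^W_{\alpha,d}:=\frac{\delta\cG^W}{\delta t^\alpha_d}\big|_{t_{>0}=0}$ for $d\ge0$, $g^W_{\alpha,-1}:=\eta_{\alpha\mu}u^\mu$, and $\d_W:=(W')^{-1}\d_x$. For a $V$-valued Laurent series $\vp$ let
$$
J(\vp):=\widehat{G_\vp},\qquad G_\vp:=\sum_{d\ge-1}(\d_W^{d+1}\vp^\alpha)\,g^W_{\alpha,d}.
$$
The sum is finite in each weight, so $J(\vp)$ acts on $\mathsf F$. It vanishes for constant $\vp$. The operator $A$ is invertible on power series in $z$ with Laurent coefficients, and $A^{-1}\vp'=-\sum_{d\ge0}z^d\d_W^{d+1}\vp$. So $G_\vp$ is a density of $\int\eta(\vp,u)dx-\cG^W_{A^{-1}\vp'}$ at $t_{>0}=0$.

\begin{lemma}\label{lemma:Heisenberg}
We have $[J(\vp),J(\chi)]=\hbar^{-1}\Res\eta(\chi,d\vp)$.
\end{lemma}

\begin{proof}
Put $f=A^{-1}\vp'$ and $\tf=A^{-1}\chi'$. By \eqref{eq:simple brackets},
$$
\{\overline G_\vp,\overline G_\chi\}=\int\eta(\vp,\chi')dx+\cG^W_{Af,\tf}-\cG^W_{f,A\tf}+\{\cG^W_f,\cG^W_\tf\}.
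$$
The last three terms cancel by $(\mathrm S_W)$. Now apply \eqref{eq:commutator}.
\end{proof}

Let $J^0$ denote the operators $J$ for $q=0$, and put $Z_\Delta:=\exp\big(\sum_g(\Delta\eps^2)^{g-1}F_g\big)$. For $\xi\in V[[z]]$ let $\d_\xi:=\sum_d\xi^\alpha_d\frac\d{\d t^\alpha_d}$.

\begin{lemma}\label{lemma:vacuum}
If $\chi$ contains only negative powers of $x$, then $\ev\circ J^0(\chi)=0$. If $\vp_1,\ldots,\vp_n$ are regular, then
$$
\ev\big(J^0(\vp_1)\cdots J^0(\vp_n)1\big)=\d_{\langle d\vp_1\rangle}\cdots\d_{\langle d\vp_n\rangle}Z_\Delta\big|_{t=0}.
$$
\end{lemma}

\begin{proof}
Here $W=\Delta x^2/2$ and $\zeta=x$. By Section \ref{subsection:reconstruction}, $\cG^W$ is $x$-independent, and its part without derivatives is $\int\sum_g\Delta^g\eps^{2g}F_g\,dx$.

Every Wick contraction contributes a factor $x^{-k}$ with $k\ge2$. In $\ev(G_\chi(x)\star m)$, the term $\eta(\chi,u)$ survives only if $u$ is contracted, and the other coefficients $\d_W^{d+1}\chi$ contain only powers $x^{-k}$ with $k\ge3$. So there is no residue, which proves the first claim.

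For $\xi\in V[[x,z]]$ consider the operator $Y_\xi:=\delta_\xi-\widehat{\cG^W_{A^{-1}\xi}}$ on $\mathsf M$. The operator $Y_{\vp'}$ induces $J^0(\vp)$ on $\mathsf F$. By $(\mathrm S_W)$ and \eqref{eq:commutator}, the $Y_\xi$ commute. Moreover, $Y_{Af}1=0$ for regular $f$. So $\ev(Y_{\xi_1}\cdots Y_{\xi_n}1)$ depends only on the classes of the $\xi_i$ modulo $A\,V[[x,z]]$. Since $Ax^k=kzx^{k-1}-\Delta x^{k+1}$, the class of $\vp'$ is represented by the $x$-independent series $\langle d\vp\rangle$.

Let $\xi$ be independent of $x$. Then $A^{-1}\xi$ is $-\xi/(\Delta x)$ plus lower powers of $x$. Set to zero all jets of positive order in $Y_\xi m$. Then only the uncontracted term with $x^{-1}$ has a residue. So, on functions of $x$-independent fields, $Y_\xi$ acts as $\d_\xi+\d_\xi\log Z_\Delta$. The second claim follows.
\end{proof}

\subsection{Change of the background}\label{subsection:background}

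We now compare $J$ with $J^0$. Give $q$ weight $2$, and let $\widetilde{\mathsf F}$ be the completion with respect to this new weight. Put $U:=-x^3/3$. The operator $\Theta:=\exp(q\delta_{U\un})$ is defined on $\widetilde{\mathsf F}$ and fixes $1$. From now on we expand $\vp$ in the coordinate $\zeta$, and $J^0(\vp)$ means that $\zeta$ is replaced by $x$ in this expansion.

\begin{lemma}\label{lemma:background}
On $\widetilde{\mathsf F}$ we have
$$
J(\vp)=\Theta J^0(\vp)\Theta^{-1}+\mu(\vp),\qquad\mu(\vp):=\hbar^{-1}\Res\eta(\vp,\un)(x-\zeta)dW.
$$
\end{lemma}

\begin{proof}
By linearity we may assume that $\vp$ is a $q$-independent function of $\zeta$. Then, at fixed $x$, we have $\d_q(\d_W^k\vp)=U\d_W^{k+1}\vp$. By \eqref{eq:flow} and \eqref{eq:first variation},
$$
\d_qg^W_{\alpha,d}=\delta_{U\un}g^W_{\alpha,d}-Ug^W_{\alpha,d-1},\qquad d\ge0.
$$
The sum over $d$ telescopes to $\d_qG_\vp=\delta_{U\un}G_\vp-U\eta(\vp,\un)$. At fixed $\zeta$ we have $\d_qx=-U/W'$, so $\d_q\mu(\vp)=-\hbar^{-1}\Res U\eta(\vp,\un)dx$. Thus $\d_q(J-\mu)=[\delta_{U\un},J-\mu]$, and $J-\mu=J^0$ at $q=0$.
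\end{proof}

\subsection{Collision of the critical points}\label{subsection:global}

Let $\mathsf G$ be the completed tensor product of the modules $\mathsf F$ at $x_+$ and $x_-$. For a pair $\vp$ of Laurent series at these points, $J(\vp)$ is now the sum of the two local operators, and $\Res$ is the sum of the two residues. The notations $J^0,\Theta,\mu,\ev$ are extended accordingly. Let $\cO_-$ be the space of $V$-valued rational functions that have poles only at $x_\pm$ and vanish at infinity.

\begin{lemma}\label{lemma:regularity}
Over $K_1$ or $K_2$, the operators $J(\chi)$, $\chi\in\cO_-$, commute, and the vectors $J(\chi_1)\cdots J(\chi_k)1$, for $k\ge0$ and unordered $\chi_i$ in a basis of $\cO_-$, form a topological basis of $\mathsf G$ over the Laurent series in $\eps$. Let $\ell$ be the coefficient of the vector $1$ in this basis. If $\vp_1,\ldots,\vp_n$ are polynomials with coefficients in $K_0$, then
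$$
\ell\big(J(\vp_1)\cdots J(\vp_n)1\big)\in K_0((\eps)).
$$
\end{lemma}

\begin{proof}
Commutativity follows from Lemma \ref{lemma:Heisenberg} and the residue theorem.

The map $m_+\otimes m_-\mapsto m_+(x_+)\star m_-(x_-)$ is invertible, preserves the weight and fixes $1$. It identifies $\mathsf G$ with the completed ring of polynomials in the linear forms $l_\chi:=\Res\eta(\chi,u)dx$, $\chi\in\cO_-$. By associativity of the Wick product, a density with rational coefficients acts in this model as follows. One contracts, in all possible ways, factors $u(x)$ with factors $l_\chi$, each contraction giving $-\hbar\chi'(x)$, and then applies $\hbar^{-1}\Res$.

For $\chi\in\cO_-$, the contraction term of $\eta(\chi,u)$ vanishes by the residue theorem. The densities $g^W_{\alpha,d}$ with $d\ge0$ have weight $\ge2$. So $\hbar J(\chi)$ is multiplication by $l_\chi$ plus operators of higher weight, and the basis property follows. With the basis $e_\alpha(x-x_\pm)^{-k}$ of $\cO_-$, all of this is defined over $K_1$, because $(x_--x_+)^{-1}=q/\Delta$.

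Now use instead the basis $e_\alpha x^b(W')^{-k}$ with $b\in\{0,1\}$ and $k\ge1$. The leading coefficient of $W'$ is invertible in $K_0$. Hence $\Res$, which is the coefficient of $x^{-1}$ at infinity, maps $K_0[x,1/W']$ to $K_0$. For the same reason the forms $l_\chi$ of this basis are $K_0$-linear coordinates on the $W'$-adic completion of $V\otimes K_0[x]$. By Lemma \ref{lemma:twist}, the $g^W_{\alpha,d}$ have coefficients in $K_0[x]$. So the polynomial ring in these $l_\chi$, the operators $J(\vp)$ for $\vp\in V\otimes K_0[x,1/W']$, and the basis property are all defined over $K_0$. The same is then true of $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:3-spin}}\label{subsection:final}

We compute $\ell$ over $K_1$, in the completion where $q$ has weight $2$. Let $\rho_i$ run over the positive powers of $\zeta$ at $x_+$ and at $x_-$. Define coefficients $B_{ij}$ by the expansions at $(x_\sigma,x_{\sigma'})$ of
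$$
B:=\frac{dx_1dx_2}{(x_1-x_2)^2}-\delta_{\sigma\sigma'}\frac{d\zeta_1d\zeta_2}{(\zeta_1-\zeta_2)^2}=\sum_{i,j}B_{ij}\,d\rho_i\,d\rho_j.
$$
Define $\theta$ near $x_\sigma$ by $d\theta=(\zeta-x+x_\sigma)dW$, and put
$$
Q:=\frac\hbar2\sum_{i,j}B_{ij}\,\eta^{\alpha\beta}J^0(\rho_ie_\alpha)J^0(\rho_je_\beta)+J^0(\theta\un).
$$
The coefficient of $d(\zeta_1^k)d(\zeta_2^l)$ in $B$ is a multiple of $q^{k+l}$, and $\theta$ is a sum of multiples of $q^{k-3}\zeta^k$ with $k\ge4$. So $Q$ converges and raises the weight, and $e^Q$ is defined.

Let $\widetilde\chi\in\cO_-$, and let $\chi$ be its principal part with respect to $\zeta$. Cauchy's formula gives $d(\widetilde\chi-\chi)=-\sum B_{ij}\,d\rho_i\Res\chi\,d\rho_j$. By Lemma \ref{lemma:Heisenberg},
$$
[Q,J^0(\widetilde\chi)]=-J^0(\widetilde\chi-\chi)-\mu(\widetilde\chi),
$$
and the right-hand side commutes with $Q$. Together with Lemma \ref{lemma:background} this gives
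$$
e^Q\Theta^{-1}J(\widetilde\chi)=J^0(\chi)e^Q\Theta^{-1}.
$$
By Lemma \ref{lemma:vacuum}, the functional $\ev\circ e^Q\Theta^{-1}$ therefore kills the images of all the $J(\widetilde\chi)$. By Lemma \ref{lemma:regularity} it is a multiple of $\ell$. Since $\mu$ vanishes on regular functions, for regular $\vp_i$ we get
\begin{equation}\label{eq:moments}
\ell\big(J(\vp_1)\cdots J(\vp_n)1\big)=\frac{\ev\big(e^QJ^0(\vp_1)\cdots J^0(\vp_n)1\big)}{\ev(e^Q1)}.
\end{equation}

By Lemma \ref{lemma:vacuum}, the numerator is obtained from $Z_\Delta(t^+)Z_{-\Delta}(t^-)$ by three operations, followed by setting $t^\pm=0$. One differentiates along the vectors $\langle d\vp_i\rangle$, shifts $t^\sigma$ by $\langle d\theta\rangle_\sigma\un$, and applies the exponential of the second order operator with kernel $\frac\hbar2\eta^{-1}\langle\!\langle B\rangle\!\rangle$. By \eqref{eq:by parts},
$$
\langle d\theta\rangle_\sigma=z\langle d\zeta-dx\rangle_\sigma=T_\sigma(z).
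$$
Further, $B=d_1d_2\mathcal L$, where $\mathcal L=\log(x_1-x_2)-\delta_{\sigma\sigma'}\log(\zeta_1-\zeta_2)$ is regular. Again by \eqref{eq:by parts},
\begin{align*}
(z_1+z_2)\langle\!\langle B\rangle\!\rangle_{\sigma\sigma'}&=\langle\!\langle dW(x_1)\,d_2\mathcal L+d_1\mathcal L\,dW(x_2)\rangle\!\rangle_{\sigma\sigma'}\\
&=\Delta_\sigma\delta_{\sigma\sigma'}-\Big\langle\!\Big\langle\frac{W'(x_1)-W'(x_2)}{x_1-x_2}dx_1dx_2\Big\rangle\!\Big\rangle_{\sigma\sigma'}.
\end{align*}
So $\langle\!\langle B\rangle\!\rangle_{\sigma\sigma'}$ is the edge factor \eqref{eq:edge}.

Take $\vp_i=p_iv_i$ with $p_i\in K_0[x]$ and $v_i\in V$. Formula \eqref{eq:moments} applies after multiplying each $p_i$ by a power of $q$. By Wick's theorem, the connected part (the joint cumulant) of \eqref{eq:moments} is the sum over connected graphs, that is,
$$
\sum_g\eps^{2g-2}\,\Omega\big(\sR_{g,n}(dp_1,\ldots,dp_n);v_1,\ldots,v_n\big).
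$$
Here unstable vertices do not occur, and the sum is finite for each $g$, because $T_\sigma=O(z^2)$ and the correlators vanish for $\sum d_i>3g-3+n$. Cumulants are polynomials in the moments. So, by Lemma \ref{lemma:regularity}, this expression has no pole at $\Delta=0$.

By \eqref{eq:by parts}, replacing $dp$ by $p\,dW$ multiplies $\langle dp\rangle_\pm$ by $z$. So we can choose $p_i\in K_0[x]$ with $\langle dp_i\rangle_\pm=z^{d_i}\langle y^{b_i}dx\rangle_\pm$. Theorem \ref{theorem:3-spin} now follows from \eqref{eq:degrees}.

\section{Proofs of the main theorems}\label{section:proofs}

In this section we show that potentials detect all classes outside a closed collection of relations. Then we deduce the three theorems of Section \ref{section:results}.

\subsection{Potentials separate classes}

\begin{lemma}\label{lemma:separation}
Let $\cI$ be a closed collection that vanishes in cohomology, and let $\gamma\in\sS_{g,n}\setminus\cI_{g,n}$ with $n\ge1$. Then, for some $K,V,\eta,\un$ and for $\nu=1$, there is a potential that satisfies $\cI$ and has $\Omega(\gamma;\cdot)\ne0$.
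\end{lemma}

\begin{proof}
Take $N>3g+2n$ and the standard form $\eta$ on $\mbC^N$. Let $\widetilde K$ be the polynomial ring in the components of generic vectors $\un,v_1,\ldots,v_n$ and of generic $S_k$-invariant linear maps $\Omega$ on $\sS_{h,k}\otimes(\mbC^N)^{\otimes k}$, $k\ge1$. Let $K$ be its quotient by the relations ($\Omega$1), ($\Omega$2) and $\Omega(\cI;\cdot)=0$. We show that $\Omega(\gamma;v_1,\ldots,v_n)\ne0$ in $K$.

By the two fundamental theorems of invariant theory \cite{Wey39}, $\widetilde K^{O(N)}$ is spanned by complete contractions. These are closed diagrams, with vertices labelled by classes and univalent vertices labelled by $\un$ or $v_i$. Apart from linearity and symmetry in the labels, the linear relations among them are the alternating sums obtained by cutting $N+1$ edges and reconnecting their first ends to their second ends in all possible ways. Averaging over $O(N)$ shows that an invariant which vanishes in $K$ is a combination of diagrams each containing one of the defining relations.

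We define $\val$ of a diagram, with values in $\sS_{g,n}/\cI_{g,n}$. It is zero unless one component has total genus $g$ and contains each $v_i$ exactly once, while all other components have genus $1$ and contain no $v_i$. In that case, glue the first component along its edges and forget the legs attached to $\un$. Each other component glues to a class in some $\sS_{1,k}$, $k\ge1$, and contributes as a factor $N$ times its integral. A circle without vertices contributes the factor $N$.

The assumptions on $\cI$ imply that $\val$ kills every diagram containing a defining relation. It sends $\Omega(\gamma;v_1,\ldots,v_n)$ to the class of $\gamma$. So it suffices to check that $\val$ kills the alternating sums.

Cut the $N+1$ edges. Using ($\Omega$1) and ($\Omega$2), reduce each piece with cut ends to one of the following: a single class with some $v_i$ attached, a single $v_i$, a single $\un$, or a bare edge. If a bare edge has both ends on the same side, the sum vanishes by antisymmetry. If its ends are on opposite sides, the sum is a partial trace of the antisymmetrizer, and so has the factor $N-N=0$. The sum also vanishes if two pieces $\un$ are on the same side.

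In the remaining case there are no bare edges and at most two pieces $\un$. If a term has nonzero value, additivity of the Euler characteristic gives $\sum(2h-2+k)\le2g+n$, where the sum is over the pieces labelled by classes in $\sS_{h,k}$. Since $k\le3(2h-2+k)$, there are at most $3(2g+n)+n+2<2N+2$ cut ends. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{theorem:relations} and \ref{theorem:classification}}

By \eqref{eq:CJ}, $\cQ$ is contained in $\cP$, and in particular it vanishes in cohomology. Let $n\ge1$ and $3d>g-1+|\mathbf b|$. By Theorem \ref{theorem:3-spin} and Lemma \ref{lemma:separation}, all the classes $\sR^d_{g,\mathbf b}\prod\psi_i^{d_i}$ lie in $\cQ$. For $n=0$ we use that $dx$ is a flat unit for the graph sum, so that $\sR^d_{g,(0)}=\pi^*\sR^d_{g,\emptyset}$ in the strata algebra \cite[Section 2]{PPZ15}. Hence
$$
(2g-2)\sR^d_{g,\emptyset}=\pi_*\big(\psi_1\sR^d_{g,(0)}\big)\in\cQ\quad\text{for }3d>g-1.
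$$
So $\cP\subset\cQ$, and Theorem \ref{theorem:relations} is proved. Theorem \ref{theorem:classification}, for every $\nu$, now follows from Theorem \ref{theorem:Q}.

\subsection{Proof of Theorem \ref{theorem:counterexample}}

We use two results of \cite{Pet16}. First, the Betti numbers of the tautological cohomology ring $RH^*(\Mct_{2,8})$ are not symmetric about half the socle degree. Second, all even cohomology of $\oM_{2,8}$ is tautological. By the first result the $\lambda_2$-pairing is degenerate. So there is a class $\gamma\in\sS_{2,8}$ that is nonzero in $H^*(\Mct_{2,8})$ and, by the second result, satisfies
\begin{equation}\label{eq:kernel}
\int_{\oM_{2,8}}\gamma\,\lambda_2\,\xi=0\quad\text{for all }\xi\in H^{\mathrm{even}}(\oM_{2,8}).
\end{equation}

Treat $\Mct_{0,1}$ and $\Mct_{0,2}$ as points. Gluing them at a marked point means forgetting or relabelling that point, respectively. Consider the finite-dimensional space
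$$
\mathsf A:=\bigoplus_{h\le2}\ \bigoplus_{I\subset\{1,\ldots,7\}}RH^*(\Mct_{h,I\sqcup\{0\}}).
$$
Let $\un$ and $v_i$ be the generators of the summands with $h=0$ and with $I=\emptyset$ and $I=\{i\}$. A class $\gamma'\in\sS_{h,k+1}$ with legs $0,\ldots,k$ defines an operation $\mathsf A^{\otimes k}\to\mathsf A$: glue the point $0$ of the $j$-th argument to the $j$-th leg and push forward. All the maps involved are proper on compact type. We declare the result zero if the total genus exceeds $2$ or if the sets $I$ overlap. Gluing two classes corresponds to composing these operations.

Let $V:=\mathsf A\oplus\mathsf A^*$, with the canonical symmetric pairing $\eta$. Define $\Omega$ to be zero unless exactly one argument lies in $\mathsf A^*$, and put
$$
\Omega(\gamma';\phi,w_1,\ldots,w_k):=\phi\big(\gamma'(w_1,\ldots,w_k)\big),\qquad\phi\in\mathsf A^*,\ w_j\in\mathsf A.
$$
Properties ($\Omega$1), with $\nu=0$, and ($\Omega$2) follow from the composition rule. The system $\Omega$ factors through cohomology, so it satisfies $\cP$. By Theorem \ref{theorem:classification} it defines a Hamiltonian $\oh$ of DR type.

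Only $g\le2$ occurs in $\oh$. Choose a basis of $V$ compatible with the summands and containing $\un$. Then each term of $\oh$ has at most ten fields outside the direction of $\un$. By (b), in a suitable density the remaining field appears without derivatives only in the cubic term. So $\oh$ is polynomial.

Label the legs of $\gamma$ by $0,\ldots,7$. Then $\gamma(v_1,\ldots,v_7)$ is the class of $\gamma$ in $\mathsf A$, so $\Omega(\gamma;\cdot)\ne0$. If $\oh$ came from a partial CohFT $c_{g,n}$, the injectivity in Theorem \ref{theorem:classification} would give $\Omega(\gamma;\cdot)=\int\gamma\lambda_2c_{2,8}(\cdot)$, which is zero by \eqref{eq:kernel}. This proves part 1.

By the main theorems of \cite{CKPPPS26}, there is a class in $\sS_{2,14}$ that vanishes in cohomology and does not lie in $\cP_{2,14}$. Lemma \ref{lemma:separation} gives a potential that satisfies $\cP$ and does not vanish on this class. The potential of a CohFT does vanish on it, so part 2 follows from Theorem \ref{theorem:classification}.

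\end{document}
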